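\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dist}{\operatorname{dist}}

\title[Endpoint local smoothing on compact manifolds]{Endpoint local smoothing
on compact manifolds and multipliers for spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Wave equation, local smoothing, spherical harmonics, multipliers}

\begin{document}

\begin{abstract}
We prove the local smoothing estimate for the wave equation with the full gain
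of $1/q$ derivatives on every compact Riemannian surface, in the optimal range
$4<q<\infty$, and on every compact manifold of dimension $n\ge3$ for
$\frac{2(n+1)}{n-1}<q<\infty$. In the dual range we obtain a necessary and
sufficient condition for a multiplier of spherical harmonics to be bounded on
$L^p(S^n)$. We also show that Riesz means on $S^2$ are of weak type $(p,p)$ at
the critical index for $1<p<4/3$.
\end{abstract}

\maketitle

\section{Endpoint Estimates for Waves and Spherical Harmonics}

Throughout, $(M,g)$ is a smooth compact Riemannian manifold without boundary, of
dimension $n\ge2$, and $\nu=\frac{n-1}2$. At a fixed time the half-wave operator
loses at most $(n-1)(\frac12-\frac1q)$ derivatives on $L^q$, $2<q<\infty$
\cite{SSS}. The local smoothing problem \cite{So91} asks how much of this loss
is recovered by integrating in time, that is, for which $s$
\begin{equation}\label{1.1}
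\|e^{-it\sqrt{-\Delta_g}}f\|_{L^q([-T,T]\times M)}\le C\|f\|_{W^{s,q}(M)}.
\end{equation}
A focusing wave shows that $s$ must be at least
$\sigma(q)=(n-1)(\frac12-\frac1q)-\frac1q$. Put
\[
q_2=4,\qquad q_n=\tfrac{2(n+1)}{n-1}\quad\text{if } n\ge3 .
\]
For $q\ge q_n$ the estimate is known for every $s>\sigma(q)$. This is due to
Beltran, Hickman and Sogge \cite{BHS} when $n\ge3$, and to Gao, Liu, Miao and Xi
\cite{GLMX} when $n=2$. They built on the Euclidean theorems of Wolff
\cite{Wo00}, Bourgain and Demeter \cite{BD}, and Guth, Wang and Zhang
\cite{GWZ}. Our first result removes the remaining loss.

\begin{thm}\label{thm1}
If $q_n<q<\infty$ and $T<\infty$, then \eqref{1.1} holds with $s=\sigma(q)$.
\end{thm}

For surfaces this range cannot be enlarged. If $q<4$ then $\sigma(q)<0$, which
is incompatible with conservation of the $L^2$ norm. At $q=4$ Besicovitch sets
give a counterexample on a flat torus (see \cite{Wo99}).

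The endpoint estimate was proved for $n\ge4$ and $q>\frac{2(n-1)}{n-3}$ by Heo,
Nazarov and Seeger \cite{HNS} in $\R^n$, and by Lee and Seeger \cite{LS} on
compact manifolds. Gan, He, Li and Wu \cite{GHLW} record as open whether it
holds for any $q$ when $n=2$ or $3$. The recently announced solution of the
Euclidean local smoothing conjecture (see \cite{Wa}) has an $\e$-loss and
concerns the flat metric.

Our second result is about the round sphere. From now on let
$P=\sqrt{-\Delta_g+\nu^2}$ and $U(t)=e^{-itP}$. Since $P-\sqrt{-\Delta_g}$ is
bounded on $L^q$, this shift has no effect on \eqref{1.1}. On $S^n$ the operator
$P$ equals $k+\nu$ on harmonics of degree $k$. Let $H_k$ be the projection onto
these, and $Z_k$ its kernel with one variable at the north pole. Fix a real
$\beta\in C_0^\infty((\frac12,2))$ with $\sum_j\beta(2^{-j}\tau)=1$ for
$\tau>0$.

\begin{thm}\label{thm2}
Let $1<p<q_n'$, and let $m(P)=\sum m_kH_k$ on $S^n$. The following are
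equivalent:
\begin{align}
&m(P)\ \text{is bounded on } L^p(S^n),\label{1.2}\\
&m(P)\ \text{is bounded on the zonal functions in } L^p(S^n),\label{1.3}\\
&\sup_{\la\ge1}\ \la^{-n/p'}\Bigl\|\sum_k\beta\bigl(\tfrac{k+\nu}\la\bigr)m_kZ_k
\Bigr\|_{L^p(S^n)}<\infty.\label{1.4}
\end{align}
\end{thm}

Clearly \eqref{1.2} implies \eqref{1.3}. Testing on the kernel of
$\beta(P/\la)$, whose $L^p$ norm is $O(\la^{n/p'})$, shows that \eqref{1.3}
implies \eqref{1.4}. On $S^2$ the exponent $q_2'=4/3$ cannot be increased.
Indeed $\|Z_k\|_p\approx k^{1/2}$ for $p\le2$, so unbounded lacunary sequences
can satisfy \eqref{1.4} when $p>4/3$.

The closest earlier theorem is that of Denson \cite{De}. He characterized the
compactly supported $m$ for which the multipliers $m(k/\la)$ are uniformly
bounded, when $n\ge4$ and $1<p<\frac{2(n-1)}{n+1}$. The Euclidean models are the
theorems of Garrig\'os and Seeger \cite{GS}, Heo, Nazarov and Seeger \cite{HNS},
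and Cladek \cite{Cl}. We also obtain the endpoint case of the summability
theorem for $S^2$ in \cite{So86}. It was known for $p\le6/5$; see Tao \cite{Ta}.

\begin{cor}\label{cor}
If $1<p<4/3$ and $\gamma=\frac2p-\frac32$, then the Riesz means
$(1+\Delta/\la^2)_+^\gamma$ map $L^p(S^2)$ to $L^{p,\infty}(S^2)$, uniformly in
$\la\ge1$.
\end{cor}

All three results come from a weighted estimate at a single frequency. By a
\emph{cutoff} we mean any real function in $C_0^\infty((0,\infty))$.

\begin{thm}\label{thm3}
If $q_n<q<\infty$ and $\beta$ is a cutoff, then, uniformly in $\la\ge1$,
\begin{equation}\label{1.5}
\int_{-T}^T\|U(t)\beta(P/\la)f\|_{L^q(M)}^q\,(1+\la|t|)^{-\nu(q-2)}\,\la\,dt
\le C\|f\|_{L^q(M)}^q .
\end{equation}
\end{thm}

The exponent $q_n$ enters only through two estimates with $\e$-loss,
\eqref{LS} and \eqref{W} below. For $n\ge3$ the preprint \cite{GHLW} proves both
at a smaller exponent, equal to $2+\frac8{3n-3}$ when $n$ is odd. Granting this,
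our theorems hold with that exponent in place of $q_n$. By the examples of
Minicozzi and Sogge \cite{MS}, the threshold in Theorem~\ref{thm1} is then
optimal in all odd dimensions.

The plan of the proof comes from Sogge's treatment of critical eigenfunction
bounds \cite{SoII}, which adapts an argument of Bourgain \cite{Bo}. There one
proves a weak-type bound at height $\alpha$ by cutting a set into separated
pieces whose size depends on $\alpha$. A localized estimate controls each piece,
a kernel bound controls the interactions in $L^2$, and known estimates handle
the other heights. We apply this to the space-time set where a wave focuses. The
pieces last $\alpha^{O(1)}$ wavelengths, so an $\e$-loss on them costs only
$\alpha^{\e}$. As in \cite{HNS}, the set may be taken to be at most
one-dimensional.

The obstacle is that the wave kernel decays only like the $(-\nu)$th power of
the distance, which is not summable over such a set when $n\le3$. In \S3 we show
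that distant interactions gain a power once a few wave packets are discarded.
This uses the high-low method of Guth, Solomon and Wang \cite{GSW}, combined
with decoupling as in \cite{GGM}. For related counts of tangent circles see
\cite{Wo00} and \cite{MO}.

\section{Wave Packets at Intermediate Scales}

In \S\S2--4 we take $\la$ large and work on the dilated manifold
$M_\la=(M,\la^2g)$. Lengths, volumes and times refer to $M_\la$, and coordinates
are dilates of those in a fixed finite atlas. We write $P$ for $P/\la$ and again
$U(t)=e^{-itP}$. A \emph{scale} is a number in $[1,c\la]$, where $c$ is small
compared with the injectivity radius of $M$. Constants do not depend on $\la$ or
on scales. The number $N$ is arbitrarily large, $\e$ is arbitrarily small, and
errors of size $O(\la^{-N})$ are omitted.

For a scale $r$ and $a,b\in S^*M_\la$, let $\rho_r(a,b)$ be the infimum of
$\int(r^{-1}|\dot x|^2+r|D\omega/ds|^2)^{1/2}ds$ over curves $(x,\omega)$ from
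$a$ to $b$ with $\omega(\dot x)=0$. By the ball-box theorem, in coordinates,
\begin{equation}\label{2.1}
\rho_r((x,\omega),(y,\omega'))\approx
|\omega\cdot(x-y)|^{1/2}+r^{-1/2}|x-y|+r^{1/2}|\omega-\omega'|.
\end{equation}
The distance from $(x,\omega)$ to the fiber $S_y^*$ is comparable to the sum of
the first two terms. The geodesic flow $\Phi_t$ preserves the contact structure,
so Jacobi field bounds give
\begin{equation}\label{2.2}
\rho_r(\Phi_ta,\Phi_tb)\approx\rho_r(a,b),\qquad |t|\lesssim r.
\end{equation}
To compare scales $r\le R$ we use, for $a=(x_a,\omega_a)$ and
$b=(x_b,\omega_b)$,
\begin{equation}\label{2.3}
\rho_{r,R}(a,b)=\inf_e\bigl(\rho_r(a,e)+\rho_R(e,b)\bigr)
\approx\rho_R(b,S^*_{x_a})+r^{1/2}|\omega_a-\omega_b|.
\end{equation}
The comparison follows from \eqref{2.1}; for the upper bound take
$e=(x_a,\omega_b)$.

A \emph{Euclidean packet} of scale $r$ at $a=(x,\omega)$ is a function
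$\varphi_a$ on $\R^n$ whose Fourier transform is supported where
$|\xi|\approx1$ and $\xi$ makes an angle $O(r^{-1/2})$ with $\omega$, and which
satisfies
\begin{equation}\label{2.4}
|\varphi_a(y)|\le C_Nr^{-\nu/2}(1+|\omega\cdot(y-x)|+r^{-1/2}|y-x|)^{-N}.
\end{equation}
Cover a large annulus by sectors of aperture $r^{-1/2}$, take a subordinate
quadratic partition of unity, and expand in Fourier series on a box around each
sector. Transfer the resulting packets to $M_\la$ as half-densities, using a
quadratic partition of unity subordinate to the atlas. We obtain functions
$\phi_a$, indexed by a family $\Gamma_r$ of points of $S^*M_\la$, such that
\begin{equation}\label{2.5}
\sum_a|\langle f,\phi_a\rangle|^2\le\|f\|_2^2,\qquad
\Bigl\|\sum_ac_a\phi_a\Bigr\|_2^2\le\sum_a|c_a|^2 .
\end{equation}
It will matter that both constants equal one. Moreover
$f=\sum\langle f,\phi_a\rangle\phi_a$ if the spectrum of $f$ lies in a
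prescribed compact subset of $(0,\infty)$.

The following counts come from \eqref{2.1} and \eqref{2.3}. A $\rho_r$-ball of
radius $s\ge1$ contains $O(s^{2n})$ points of $\Gamma_r$, and its projection to
$M_\la$ has volume $O(s^{n+1}r^\nu)$. Given one of $a\in\Gamma_r$ and
$b\in\Gamma_R$, there are $O(s^{2n}(R/r)^\nu)$ choices of the other with
$\rho_{r,R}(a,b)\le s$.

\begin{lmm}\label{transfer}
Let $r\le R$ be scales, $|t|\lesssim R$, $a\in\Gamma_r$ and $b\in\Gamma_R$. Then
\begin{align}
|\langle\beta(P)U(t)\phi_b,\phi_a\rangle|
&\lesssim(r/R)^{\nu/2}(1+\rho_{r,R}(a,\Phi_tb))^{-N},\label{2.6}\\
|\beta(P)U(t)\phi_b(y)|&\lesssim R^{-\nu/2}(1+\rho_R(\Phi_tb,S_y^*))^{-N}.
\label{2.7}
\end{align}
For cutoffs $\beta$ supported in a fixed compact set, the constants are bounded
by a multiple of some $C^k$ norm of $\beta$.
\end{lmm}

\begin{proof}
Divide all lengths by $R$. The manifolds $M_{\la/R}$ have uniformly bounded
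geometry. On them $\beta(P)U(t)$ is a Fourier integral operator of order zero,
at frequency $R$ and bounded time, plus a kernel that is
$O(R^{-N}(1+\dist)^{-N})$. The matrix of such an operator in a frame of wave
packets decays rapidly, with respect to $\rho_R$, away from the graph of its
canonical transformation (\cite{Sm}; see also \cite{CD}, \cite{HPR}). This is
\eqref{2.6} for $r=R$.

For the remaining assertions, expand $\beta(P)U(t)\phi_b$ in the packets of
scale $R$ of one chart. Then \eqref{2.7} follows from \eqref{2.4}. Packets of
scales $r$ and $R$ in one chart have negligible inner product unless their
directions differ by $O(r^{-1/2})$. In that case integrating the product of the
bounds \eqref{2.4} gives \eqref{2.6}.
\end{proof}

A \emph{slab} is an interval $I$ of times, together with a scale $r\ge|I|$ and a
base time $t_I\in I$. For a space-time point $z=(t_z,y_z)$ put
\[
F_z=U(-t_z)\beta(P)\delta_{y_z},\qquad
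\cC_I(z)=\Phi_{t_I-t_z}(S^*_{y_z}),\qquad d_I(z,a)=\rho_r(a,\cC_I(z)).
\]
Thus $F_z$ is the initial value of a wave that focuses at $z$, and $d_I(z,a)$
measures how far the packet $a$ is from passing through $z$. If $t_z\in I$, then
by \eqref{2.2}
\begin{equation}\label{2.8}
\#\{a\in\Gamma_r:d_I(z,a)\le s\}\lesssim s^{2n}r^\nu,\qquad s\ge1 .
\end{equation}

\begin{lmm}\label{inherit}
Let $I\subset I'$ be slabs of scales $r\le R$, and let $t_z\in I$ and $s\ge1$.
If $d_I(z,a)\le s$ and $\rho_{r,R}(a,\Phi_{t_I-t_{I'}}b)\le s$, then
$d_{I'}(z,b)\lesssim s$. Given $z$ and $b$, there are $O(s^{2n})$ such
$a\in\Gamma_r$.
\end{lmm}

\begin{proof}
By \eqref{2.2} we may flow everything to time $t_z$. There is then a point $e$
with $\rho_r(a,e)+\rho_R(e,b)\lesssim s$, and
$\rho_R(e,S^*_{y_z})\lesssim\rho_r(e,S^*_{y_z})\lesssim s$. This proves the
first claim. The second holds because $\rho_r(a,(y_z,\omega_b))\lesssim s$.
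\end{proof}

\begin{lmm}\label{support}
Let $r\le R$ be scales and $1\le\Lambda\le\la$.

{\rm(a)} If $|t|\lesssim R$ and $a\in\Gamma_r$, then
$\|\beta(P)U(t)\phi_a\|_1\lesssim R^\nu r^{-\nu/2}$. For each $\rho_r$-ball $B$
of radius $s\ge1$ there is a set $X\subset M_\la$, depending on $t$, with
\[
|X|\lesssim(\Lambda s)^{n+1}R^{2\nu}r^{-\nu},\qquad
\|\beta(P)U(t)\phi_a\|_{L^1(X^c)}\lesssim\Lambda^{-N}R^\nu r^{-\nu/2}
\quad(a\in B).
\]

{\rm(b)} If $|t_z|\lesssim R$, then $\|F_z\|_1\lesssim R^\nu$. For each
space-time cube $Q$ of side $r$ on which $|t|\lesssim R$ there is a set $X$ with
\[
|X|\lesssim\Lambda^{2n+2}rR^{2\nu},\qquad
\|F_z\|_{L^1(X^c)}\lesssim\Lambda^{-N}R^\nu\quad(z\in Q).
\]
\end{lmm}

\begin{proof}
(a) Expand $\beta(P)\phi_a$ in the packets $\phi_b$ of scale $R$. By \eqref{2.6}
the coefficients have $\ell^1$ norm $O((R/r)^{\nu/2})$. By \eqref{2.7} each
evolved packet has $L^1$ norm $O(R^{\nu/2})$. This gives the first bound, and
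the terms with $\rho_{r,R}(a,b)>\Lambda$ gain a factor $\Lambda^{-N}$.

By \eqref{2.3} the other $b$ lie within $\rho_R$-distance $O(\Lambda s)$ of a
cap of radius $O(\Lambda sr^{-1/2})$ in the fiber through the center of $B$.
They are therefore covered by $O((R/r)^\nu)$ balls of $\rho_R$-radius
$O(\Lambda s)$. Double these balls, apply $\Phi_t$, and let $X$ be the union of
their projections. Then use \eqref{2.7} off $X$.

(b) Expand $F_z$ in packets of scale $r$ at a time belonging to $Q$. By
\eqref{2.7} and \eqref{2.8} the coefficients have $\ell^1$ norm $O(r^{\nu/2})$.
Outside a ball of radius $C\Lambda r^{1/2}$, which depends only on $Q$, they
have $\ell^1$ norm $O(\Lambda^{-N}r^{\nu/2})$. Now apply (a).
\end{proof}

We shall use three known estimates. Let $q_c=\frac{2(n+1)}{n-1}$ and $q_0=q_n$.
The first two are
\begin{align}
\|\beta(P)U(t)f\|_{L^{q_0}([-r,r]\times M_\la)}
&\lesssim r^{\nu(1-2/q_0)+\e}\|f\|_{q_0},&&1\le r\lesssim\la,\label{LS}\\
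\Bigl\|\sum_{a\in\Gamma_r}c_a\beta(P)U(t)\phi_a\Bigr\|_{L^{q_c}([-r,r]\times M_\la)}
&\lesssim r^{1/q_c+\e}\|c\|_{\ell^{q_c}},&&1\le r\le c\la.\label{D}
\end{align}
Estimate \eqref{LS} is local smoothing with $\e$-loss, from \cite{GLMX} and
\cite{BHS}. Estimate \eqref{D} is the variable coefficient decoupling theorem of
\cite{BHS}. That theorem bounds the $L^{q_c}$ norm of a wave by
$r^{1/q_c+\e}(\sum_\theta\|v_\theta\|_{q_c}^{q_c})^{1/q_c}$, up to rapidly
decaying errors, where the $v_\theta$ are its pieces in sectors of aperture
$r^{-1/2}$. In our case
$\sum\|v_\theta\|_{q_c}^{q_c}\lesssim r^{1+\nu(1-q_c/2)}\sum|c_a|^{q_c}
=\sum|c_a|^{q_c}$. Both theorems are proved for Fourier integral operators, with
constants uniform over bounded families of uniformly nondegenerate phases. We
have applied them at frequency $r$ on the unit balls of $M_{\la/r}$.

For the third estimate define the \emph{density} of a sequence by
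$\cW(c)=\sup s^{-\frac{n+1}2}\|c\|_{\ell^2(B)}$, where $B$ runs over
$\rho_r$-balls of radius $s\in[1,r^{1/2}]$. This notion comes from \cite{GWZ}
and \cite{GHLW}. For Euclidean packets at $1$-separated points,
\begin{equation}\label{W}
\Bigl\|\sum c_ae^{-it|D|}\varphi_a\Bigr\|_{L^{q_0}([-r,r]\times\R^n)}^{q_0}
\lesssim r^\e\bigl(r^{\nu/2}\cW(c)\bigr)^{q_0-2}\|c\|_{\ell^2}^2 .
\end{equation}
If $q_0=q_c$, this follows from the flat case of \eqref{D}, since
$|c_a|\le\cW(c)$.

If $n=2$ and $q_0=4$, let $G$ be the wave multiplied by a band-limited Schwartz
function of $t/r$. Theorem~1.3 of \cite{GWZ} states that
\[
\|G\|_4^4\lesssim r^\e\sum_s\sum_\tau\sum_V|V|^{-1}
\Bigl(\int_V\sum_{\theta\subset\tau}|G_\theta|^2\Bigr)^2 .
\]
Here $s\in[1,r^{1/2}]$ is dyadic, $\tau$ runs over sectors of aperture
$sr^{-1/2}$, and $V$ runs over a tiling by the associated
$s^2\times sr^{1/2}\times r$ planks. The packets with directions in $\tau$ that
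meet $V$ lie in a $\rho_r$-ball of radius $O(s)$. Summing over dilates of this
ball to include the tails, we bound each integral by
$Crs^3\cW(c)^2\approx r^{-1/2}|V|\cW(c)^2$. For each $s$ the integrals add up to
$O(r\|c\|_2^2)$, and \eqref{W} follows.

There is a constant $\delta_0>0$ such that \eqref{W} also holds on $M_\la$, for
$\sum c_a\beta(P)U(t)\phi_a$, whenever $r\le\la^{\delta_0}$. Indeed, by
\eqref{2.7} it suffices to consider packets in one ball of radius $r$. Freeze
the metric at its center. Write $\beta(P)U(t)$ as a superposition of the
operators $\cos\tau P$ and use Duhamel's formula. This shows that each wave
differs from a Euclidean one by $O(r^C/\la)$.

Finally, in all three estimates Lebesgue measure may be replaced by any measure
that gives mass $O(1)$ to unit space-time balls. To see this, let
$\tilde\beta=1$ on the spectrum of a wave $v$, and average the identity
$v(t)=\tilde\beta(P)U(-\tau)v(t+\tau)$ over a unit interval of $\tau$. The
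kernel in this identity decays rapidly.

\section{Bounds for Distant Interactions}

Given $z^*=(t^*,y^*)$, let
\[
\psi(t,y)=\pm\dist(y,y^*)-(t-t^*),
\]
where $\pm$ is the sign of $t-t^*$. The light cone of $z^*$ is $\{\psi=0\}$, and
$d_y\psi$ is the direction of its rays. The first lemma says that, once a few
directions are excluded, a set of dimension at most $5/4$ has few points near
any distant cone.

\begin{lmm}\label{cone}
Let $I$ be an interval whose length $r$ is a large scale. Let
$Z\subset I\times M_\la$ be a finite set with at most $C_1\ell^{5/4}$ points in
each ball of radius $\ell\in[1,r]$, and let $\kappa\ge1$. Then there are sets
$B_z\subset S^*_{y_z}$, each a union of caps of radius at least $r^{-1/2}$, with
\begin{equation}\label{3.1}
\sum_{z\in Z}|B_z|\lesssim r^\e\kappa^{-1/5}\#Z,
\end{equation}
such that for every $z^*$ with $r\le D=\dist(t^*,I)\le c\la$,
\begin{equation}\label{3.2}
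\#\{z\in Z:|\psi(z)|\le C_1,\ d_y\psi(z)\notin B_z\}
\lesssim r^\e\kappa\,r^\nu(D/r)^{2\nu}.
\end{equation}
\end{lmm}

\begin{proof}
Let $\vartheta(y)\in S^{n-1}$ be the angular variable in geodesic polar
coordinates about $y^*$. Both $\psi$ and $\vartheta$ are annihilated by the
vector field $\partial_t+\nabla_y\psi$. We only ever count points with
$|\psi|\le r/2$. For dyadic $h\ge1$ put $\sigma_h=(rh)^{1/2}/D$. A
\emph{sector} of thickness $h$ is a set
\[
\Sigma=\{t\in I,\ |\psi|\le h,\ |\vartheta-\vartheta_0|\le\sigma_h\},
\]
where any $\vartheta_0$ and any $z^*$ as in the statement are allowed. Its
\emph{core} is the same set with $c_1h$ and $c_1\sigma_h$ in place of $h$ and
$\sigma_h$, for a small constant $c_1$. Its \emph{axis}
$a_\Sigma(t)\in S^*M_\la$ is the ray $\psi=0$, $\vartheta=\vartheta_0$.

Choose an even Schwartz function $\zeta\ge1_{[-1,1]}$ with $\hat\zeta$ compactly
supported, and an even smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. For
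a large dyadic constant $H$ write $\zeta=\zeta_{\rm hi}+\zeta_{\rm lo}$, where
$\hat\zeta_{\rm lo}=\hat\zeta\,\chi(H\,\cdot\,)$. With $C$ independent of $H$,
\begin{equation}\label{3.3}
|\zeta_{\rm lo}|\le C\sum_{2^j\ge H}2^{-j}1_{[-2^j,2^j]} .
\end{equation}
Put
\[
A_\Sigma=\chi\Bigl(\frac{|\vartheta-\vartheta_0|}{\sigma_h}\Bigr)
\chi\Bigl(\frac\psi{(rh)^{1/2}}\Bigr),\qquad
\Psi_\Sigma=\zeta_{\rm hi}(\psi/h)A_\Sigma,\qquad
[\Sigma]=\Bigl|\sum_{z\in Z}\Psi_\Sigma(z)\Bigr|.
\]
Call $\Sigma$ \emph{heavy} if $h\le r^{1-\e}$ and
$[\Sigma]\ge\max(\kappa h^{5/4},\frac12\#(Z\cap\Sigma))$. Let $B_z$ be the
union, over all heavy sectors whose cores contain $z$, of the caps of radius
$(h/r)^{1/2}$ about $d_y\psi(z)$.

To prove \eqref{3.1}, fix $h$ and divide all lengths by $h$. The interval now
has length $r_1=r/h$, and unit balls contain $O(h^{5/4})$ points of $Z$. Take
the initial time of $I$ to be $0$. Select a maximal family of heavy sectors of
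this thickness for which the points $a_\Sigma(0)$ are $c_1$-separated in
$\rho_{r_1}$. We claim that for this family
\begin{equation}\label{3.4}
\Bigl\|\sum c_\Sigma\Psi_\Sigma\Bigr\|_{\ell^{q_c}(Z)}
\lesssim h^{\frac5{4q_c}}\,r_1^{\frac\nu2+\frac1{q_c}+\e}\|c\|_{\ell^{q_c}}.
\end{equation}

We have $\Psi_\Sigma=2\operatorname{Re}\Psi^+_\Sigma$, where
$\Psi_\Sigma^+=\int e^{i\tau\psi}b(\tau)A_\Sigma\,d\tau$ for a fixed cutoff $b$.
The amplitude $A_\Sigma$ is supported within $O(r_1^{1/2})$ of the axis, and
there
\[
|\partial^\mu\psi|\lesssim r_1^{1-|\mu|},\qquad
|\partial^\mu A_\Sigma|\lesssim r_1^{-|\mu|/2}.
\]
Let $\tilde\beta$ be a cutoff equal to one near the support of $b$. Apply the
usual expansion of a pseudodifferential operator acting on
$e^{i\tau\psi}A_\Sigma$, in which each order gains $r_1^{-1/2}$. It gives
$\tilde\beta(P)\Psi_\Sigma^+=\Psi_\Sigma^+$. It also shows that
$r_1(\partial_t+iP)\tilde\beta(P)\Psi_\Sigma^+$ has the same form as
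$\Psi^+_\Sigma$, with an amplitude depending smoothly on $\tau$. This is because
the first two terms of the expansion vanish:
\[
\partial_t\psi+|d_y\psi|=0,\qquad(\partial_t+\nabla_y\psi)A_\Sigma=0.
\]
The remainders are $O(r_1^{-N}(1+\dist/r_1)^{-N})$, with the distance taken to
the axis, and are harmless in \eqref{3.4}.

By integration by parts, a function of this form has, at time $t$, coefficients
$O(r_1^{\nu/2}(1+\rho_{r_1}(a,a_\Sigma(t)))^{-N})$ with respect to the packets
$a\in\Gamma_{r_1}$. The axes stay separated by \eqref{2.2}. By Schur's test, a
sum of such functions with weights $c_\Sigma$ has coefficients of $\ell^{q_c}$
norm $O(r_1^{\nu/2}\|c\|_{\ell^{q_c}})$. Duhamel's formula, Minkowski's
inequality and \eqref{D} now give \eqref{3.4}.

Let $p=q_c'\ge6/5$, so that $\frac\nu2+\frac1{q_c}=\frac\nu p$. By heaviness and
the dual of \eqref{3.4}, the selected sectors satisfy
\[
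\sum\#(Z\cap\Sigma)\le2(\kappa h^{5/4})^{1-p}\sum[\Sigma]^p
\lesssim r^\e\kappa^{-1/5}r_1^\nu\,\#Z .
\]
Every heavy sector $\Sigma'$ of this thickness has its axis within $c_1$ of that
of a selected sector $\Sigma$. If $z$ is in the core of $\Sigma'$, then
\eqref{2.2} and the bound on $\partial^2\psi$ give
$\rho_{r_1}(a_\Sigma(t_z),S^*_{y_z})\lesssim c_1^{1/2}$. Hence $z\in\Sigma$ if
$c_1$ is small. Also, the cap that $\Sigma'$ contributes to $B_z$ lies within
$O(r_1^{-1/2})$ of the direction of $a_\Sigma(t_z)$. So each selected $\Sigma$
accounts for at most $Cr_1^{-\nu}\#(Z\cap\Sigma)$ of $\sum|B_z|$. Summing over
$h$ gives \eqref{3.1}.

To prove \eqref{3.2}, return to the original units and fix $z^*$. Let $\Omega$
be the set of values of $\vartheta$ at the points counted in \eqref{3.2}. If
$\vartheta_0\in\Omega$ and $h\ge C_1/c_1$, the corresponding sector is not
heavy. Since $\#(Z\cap\Sigma)\le\sum_Z\zeta(\psi/h)A_\Sigma$, it follows that
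\[
\#(Z\cap\Sigma)\le\kappa h^{5/4}+2\sum_Z|\zeta_{\rm lo}(\psi/h)|A_\Sigma,
\qquad h\le r^{1-\e}.
\]
Put $V=r^\nu(D/r)^{2\nu}$ and
\[
n_h=\#\{z\in Z:|\psi|\le h,\ \dist(\vartheta,\Omega)\le\sigma_h/2\}.
\]
Sum the preceding inequality over a maximal $\sigma_h/2$-separated subset of
$\Omega$, which has $O(h^{-\nu}V)$ elements. As $\nu\ge1/2$, \eqref{3.3} gives
\[
n_h\le C\kappa h^{3/4}V+C\sum_{2^j\ge H}2^{-j}n_{2^jh},
\qquad C_1/c_1\le h\le r^{1-\e},
\]
with $C$ independent of $H\ge16$.

The region $|\psi|\le r/2$ is covered by $O((D/r)^{2\nu})$ balls of radius $r$.
So $n_h\lesssim r^{3/4}V\le r^\e h^{3/4}V$ when $h>r^{1-\e}$. Choose $H$ with
$C\sum_{2^j\ge H}2^{-j/4}\le\frac12$. Downward induction then gives
$n_h\lesssim r^\e\kappa h^{3/4}V$ for all $h\ge C_1/c_1$. The smallest such $h$
yields \eqref{3.2}.
\end{proof}

From now on $E$ is a finite subset of a translate of $\mathbb Z^{n+1}$, with its
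spatial points in one chart. We call it \emph{$u$-sparse} up to scale $r$ if
$\#(E\cap Q)\le u\,\ell(Q)$ for all dyadic cubes of side $\ell(Q)\in[1,r]$. We
write $d_I(E,a)=\min_{z\in E}d_I(z,a)$. Applying Lemma~\ref{cone} at a coarser
resolution gives a power gain.

\begin{lmm}\label{good}
There is an $\eta=\eta(n)>0$ with the following property. Let $I$ be a slab of
large scale $r$, and let $E\subset I\times M_\la$ be $r^\eta$-sparse up to scale
$r$. Then there is a set $\cG\subset\Gamma_r$ such that
\begin{equation}\label{3.5}
\#\{a\notin\cG:d_I(E,a)\le r^\eta\}\lesssim r^{\nu-\eta}\#E
\end{equation}
and, whenever $r^{1-\eta}\le|t-t^*|\le D\le c\la$ for all $t\in I$,
\begin{equation}\label{3.6}
\#\{a\in\cG:d_I(z^*,a)\le r^\eta\}\lesssim r^{\nu-\eta}(D/r)^{2\nu}.
\end{equation}
\end{lmm}

\begin{proof}
Put $s=r^\eta$, and let $w_0\approx r^{1/100}$ be dyadic. Cover $I$ by $O(s)$
intervals of length $r_1=r/(2s)$. We treat the part of $E$ in each of them
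separately, still calling it $E$, and take the union of the resulting sets
$\cG$.

For $z\in E$ choose a dyadic cube $Q(z)\ni z$, with side in $[w_0,r_1]$, that
maximizes $\#(E\cap Q)\ell(Q)^{-5/4}$. Sparsity gives
$\ell(Q(z))\le s^4w_0^5\le r^{1/10}$. Sort these cubes into $O(\log^2r)$ classes
in which the side $w$ is fixed and $k\le\#(E\cap Q)<2k$ for a fixed $k$. By
maximality, a dyadic cube of side $\ell\in[w,r_1]$ contains at most
$2(\ell/w)^{5/4}$ cubes of a class. Pick one point of $E$ in each cube of the
class. Lemma~\ref{cone} applies to these points on $M_{\la/w}$, with $r_1/w$ in
place of $r$ and with $\kappa=w_0^{1/4}$. Denote the resulting sets by $B_Q$.

Call $\omega\in S^*_{y_z}$ \emph{admissible} if its distance from $B_{Q(z)}$, in
coordinates, exceeds $(w/r_1)^{1/2}$. Let $\cG$ consist of those $a$ that are
within $\rho_r$-distance $s$ of $\Phi_{t_I-t_z}(y_z,\omega)$ for some $z\in E$
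and some admissible $\omega$. The inadmissible directions at $z$ are covered by
$O(r^\nu|B_{Q(z)}|)$ caps of radius $r^{-1/2}$. By \eqref{3.1}, the left side of
\eqref{3.5} is therefore $O(r^\e s^{2n}w_0^{-1/20}r^\nu\#E)$.

Now let $a\in\cG$ arise from $(z,\omega)$, and suppose that $d_I(z^*,a)\le s$.
By \eqref{2.2}, $(y_z,\omega)$ is within $O(s)$ of a ray through $z^*$ at time
$t_z$. Since $|\partial^2\psi|\lesssim s/r$ nearby, \eqref{2.1} gives
\[
|\psi(z)|\lesssim s^3,\qquad|\omega-d_y\psi(z)|\lesssim s^2r^{-1/2}.
\]
If $\eta$ is small, it follows that the point picked in $Q(z)$ has
$|\psi|\lesssim w$ and $d_y\psi\notin B_{Q(z)}$. By \eqref{3.2} there are
$O(r^\e s^Cw_0^{-1/4}r^\nu(D/r)^{2\nu})$ such cubes. Each accounts for $O(s^C)$
packets, because $a$ is within $O(s^2)$ of the ray through $z^*$ aimed at that
cube. Both claims follow when $\eta$ is small.
\end{proof}

Fix $\delta>0$, small compared with $\eta$. For dyadic $r$ choose cutoffs
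$0\le\beta_r\le1$ with supports in one compact subset of $(0,\infty)$. We
require that $\beta_1=1$ on the support of $\beta$, that $\beta_{2r}=1$ on the
support of $\beta_r$, and that $|\beta_r^{(j)}|\le C_j(\log2r)^{2j}$. For a slab
of dyadic scale $r$ put
\[
u_{I,a}=\beta_r(P)U(-t_I)\phi_a,\qquad a\in\Gamma_r .
\]
These functions satisfy \eqref{2.5}. Lemmas~\ref{transfer} and \ref{support}
apply to them with the loss of a power of $\log2r$. Given $I$, $E$ and $\cG$ as
in Lemma~\ref{good}, we call $\sum c_au_{I,a}$ a \emph{regular sum} for $(I,E)$
if each of its terms satisfies
\begin{equation}\label{3.7}
d_I(E,a)\le r^\delta,\qquad a\in\cG,\qquad|c_a|\le r^{\delta-\nu/2}.
\end{equation}
The next lemma takes the place of the kernel bound in \cite{SoII}.

\begin{lmm}\label{far}
Let $I$ and $I^*$ be slabs of large dyadic scales $r,r^*\le D\le c\la$. Assume
that $Dr^{-2\delta}\le|t-t^*|\le D$ for all $t\in I$ and $t^*\in I^*$. If $v$ is
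a regular sum for $(I,E)$, then
\begin{equation}\label{3.8}
|\langle v,u_{I^*,a^*}\rangle|\lesssim
r^{2\delta}(\log r^*)^C(D/r)^\nu(r^*)^{-\nu/2},\qquad a^*\in\Gamma_{r^*}.
\end{equation}
If also $r^*\le r^{10}$ and $v^*$ is a regular sum for $(I^*,E^*)$, then
\begin{equation}\label{3.9}
|\langle v,v^*\rangle|\lesssim r^{-\eta/2}(D/r)^\nu\#E^* .
\end{equation}
\end{lmm}

\begin{proof}
Regard the convex hull of $I\cup I^*$ as a slab of scale $D$ with base time
$t_I$, and compute the inner products using its packets $b\in\Gamma_D$. By
\eqref{2.6} the coefficients of $v$ are $O(r^{2\delta}D^{-\nu/2}(D/r)^\nu)$.
Those of $u_{I^*,a^*}$ have $\ell^1$ norm $O((\log r^*)^C(D/r^*)^{\nu/2})$. This
gives \eqref{3.8}. In the same way,
\[
|\langle v,v^*\rangle|\lesssim r^{12\delta}D^{-\nu}\sum_{z^*\in E^*}
\sum_{a,b,a^*}\bigl(1+\rho_{r,D}(a,b)
+\rho_{r^*,D}(a^*,\Phi_{t_{I^*}-t_I}b)\bigr)^{-N},
\]
where $a\in\cG$ and $d_{I^*}(z^*,a^*)\le r^{10\delta}$.

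Fix $z^*$, put $\cC=\cC_I(z^*)$, and count the triples for which both distances
are at most $s$, where $s\ge r^{10\delta}$. By Lemma~\ref{inherit},
$\rho_D(b,\cC)\lesssim s$, and each $b$ allows $O(s^{2n})$ choices of $a^*$. By
\eqref{2.8} there are thus $O(s^{6n}D^\nu(D/r)^\nu)$ triples. Taking $N$ large,
we see that the triples with a distance exceeding $r^{10\delta}$ contribute
$O(r^{-1}D^{2\nu}r^{-\nu})$ to the inner sum.

Now let $s=r^{10\delta}$. The set $\cC$ consists of the unit conormals, with one
orientation, to a geodesic sphere of radius at least $Dr^{-2\delta}$. It
contains a point $e$ with $\rho_D(b,e)+\rho_{r,D}(a,e)\lesssim s$. So $x_a$ is
within $O(sD^{1/2})$ of $x_e$, and within $O(s^2)$ of the tangent plane there.
Let $e'\in\cC$ lie over the point of the sphere nearest to $x_a$. The bound on
the curvature of the sphere gives
\[
\dist(x_a,x_{e'})\lesssim r^{C\delta},\qquad
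|\omega_e-\omega_{e'}|\lesssim r^{C\delta}D^{-1/2}.
\]
Hence $\rho_r(a,e')+\rho_D(b,e')\lesssim r^{C\delta}$. Thus $a$ is counted in
\eqref{3.6}. Since $e'$ depends only on $a$, each such $a$ belongs to
$O(r^{C\delta})$ triples. The inner sum is therefore
$O(r^{C\delta-\eta}D^{2\nu}r^{-\nu})$, which gives \eqref{3.9}.
\end{proof}

\section{Weak-Type Bounds at a Single Frequency}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $p_0=q_0'$ and $\langle t\rangle=1+|t|$. On $M_\la$ the dual form of
\eqref{1.5} is
\begin{equation}\label{4.1}
\Bigl\|\int_{|t_z|\le T\la}h(z)\langle t_z\rangle^\nu F_z\,dz\Bigr\|_p^p
\lesssim\int|h(z)|^p\langle t_z\rangle^{2\nu}dz,\qquad1<p<p_0 .
\end{equation}
By symmetry and a partition of unity, we may assume that $t_z\ge0$ and that
$y_z$ lies in one chart. Averaging over translates of $\mathbb Z^{n+1}$ replaces
the integrals by sums.

Let $R_0$ be the largest dyadic number with $2R_0\le c\la$. Divide the times
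into \emph{blocks}: the interval $[0,1)$, the dyadic intervals $[R,2R)$ with
$1\le R\le R_0$, and $O(1)$ further dyadic intervals of length $R_0$. We write
$R$ for the length of a block $J$. For finite sets $E_J$ with times in $J$, and
numbers $|h_z|\le1$, put
\[
f=\sum_JR^\nu\sum_{z\in E_J}h_zF_z,\qquad\fm=\sum_JR^{2\nu}\#E_J .
\]
Lemma~\ref{support}(b) gives $\|f\|_1\lesssim\fm$. It is enough to prove, for
large $\alpha$,
\begin{equation}\label{4.2}
|\{|f|>\alpha\}|\lesssim\alpha^{-p_0+\e}\,\fm .
\end{equation}
Indeed, the two bounds give restricted weak type $(p,p)$ for every
$p\in[1,p_0)$, and interpolation \cite[Chapter V]{SW} gives \eqref{4.1}.

Let $L=\alpha^A$, where $A$ is large compared with $n/\delta$. By the dual of
\eqref{LS}, the blocks with $R\le L^{1/\delta_0}$ contribute
$O(L^\e\fm^{1/p_0})$ to the $L^{p_0}$ norm. This is acceptable, since $\e$ is
chosen after $A$. So we may assume that every block has $R>L^{1/\delta_0}$. In
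particular $L\le\la^{\delta_0}$, and \eqref{W} is available on $M_\la$ up to
scale $L$.

Fix a block and write $E=E_J$. We shall construct a set $X_J$, and a regular sum
$v_J$ of scale $R$ for a subset of $E$, such that
\begin{gather}
\|v_J\|_2^2\lesssim L^\e\alpha^{2-p_0}\#E,\qquad
|X_J|\lesssim L^\e\alpha^{-p_0}R^{2\nu}\#E,\label{4.3}\\
\Bigl\|\sum_{z\in E}h_zF_z-v_J\Bigr\|_{L^1(X_J^c)}\lesssim\alpha^{-1}R^\nu\#E .
\label{4.4}
\end{gather}

\emph{Making $E$ sparse.} Consider the maximal dyadic cubes with
$1\le\ell(Q)\le R$ and $\#(E\cap Q)>\alpha^{2n+4}\ell(Q)$. Apply
Lemma~\ref{support}(b) to each of them with $\Lambda=\alpha$. The resulting sets
have total measure $O(\alpha^{-2}R^{2\nu}\#E)$, and we put them in $X_J$. The
points in these cubes then contribute acceptably to \eqref{4.4}. After deleting
them, $E$ is $\alpha^{2n+4}$-sparse up to scale $R$.

\emph{Separating the pieces.} Let $K$ be a large dyadic constant, depending on
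$\delta$. Take scales $r_k=K^kr_0$, $0\le k\le k_J$, with $L/K<r_0\le L$ and
$r_{k_J}=R$. We use a random grid, as in \cite{NTV}. For a shift $\tau$, delete
the points whose time lies within $r_k^{1-\delta}$ of $\tau+r_k\mathbb Z$ for
some $k<k_J$. For a suitable $\tau$ this deletes $O(r_0^{-\delta}\#E)$ points,
which is acceptable in \eqref{4.4}.

For $k<k_J$ each interval of the grid $\tau+r_k\mathbb Z$ cuts out a piece $E_I$
of $E$. We let $I$ be the convex hull of its times, regarded as a slab of scale
$r_k$. At level $k_J$ there is one piece, $E$ itself. Each slab has at most
$K+1$ children. Distinct slabs of level $k$ are at least $r_k^{1-\delta}$ apart,
and every piece of level $k$ is $r_k^\eta$-sparse.

\emph{The smallest pieces.} Let $I$ have scale $r=r_0$, and put
$f_I=\sum_{z\in E_I}h_zF_z$. Then $f_I=\sum c_au_{I,a}$, where
$c_a=\langle f_I,u_{I,a}\rangle$. By \eqref{2.7},
\begin{equation}\label{4.5}
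|c_a|\lesssim r^{-\nu/2}\sum_{z\in E_I}(1+d_I(z,a))^{-N}.
\end{equation}
Suppose that a restriction $c'$ of this sequence has $r^{\nu/2}\cW(c')\le\mu$.
By H\"older's inequality and \eqref{W} for counting measure on $E_I$,
\[
\|c'\|_2^2=\Bigl\langle f_I,\sum c'_au_{I,a}\Bigr\rangle
\lesssim(\#E_I)^{1/p_0}\bigl(r^\e\mu^{q_0-2}\|c'\|_2^2\bigr)^{1/q_0}.
\]
Therefore
\begin{equation}\label{4.6}
\|c'\|_2^2\lesssim r^\e\mu^{2-p_0}\#E_I .
\end{equation}

Let $\mu$ run down through the numbers $2^j\alpha$, $j\ge0$, starting from one
that exceeds $r^{\nu/2}\cW(c)$. At stage $\mu$ the remaining sequence has
$r^{\nu/2}\cW\le2\mu$. As long as some ball of radius $s\in[1,r^{1/2}]$ carries
remaining coefficients with $\sum|c_a|^2>\mu^2r^{-\nu}s^{n+1}$, remove those
coefficients. By \eqref{4.6}, the radii of the balls used at this stage satisfy
\[
\sum s^{n+1}\lesssim r^{\nu+\e}\mu^{-p_0}\#E_I .
\]
Apply Lemma~\ref{support}(a) to all these balls with $\Lambda=L^\e$, and add the
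resulting sets to $X_J$. Summing over $\mu$ and $I$ gives the bound for $|X_J|$
in \eqref{4.3}. Since $\sum|c_a|\lesssim r^{\nu/2}\#E_I$, the removed packets
contribute acceptably to \eqref{4.4}. If $\cE_0$ is the sum of $|c_a|^2$ over
the surviving packets of all slabs of level zero, then
\begin{equation}\label{4.7}
\cE_0\lesssim L^\e\alpha^{2-p_0}\#E .
\end{equation}

\emph{Merging the pieces.} At level zero let $v_I$ be the sum of the surviving
terms that satisfy \eqref{3.7}. For a slab $I$ of level $k\ge1$, define
inductively
\[
f_I=\sum_{I'\text{ a child of }I}v_{I'}=\sum_ac_au_{I,a},\qquad
c_a=\langle f_I,u_{I,a}\rangle .
\]
Again let $v_I$ be the sum of the terms satisfying \eqref{3.7}. For $k\ge1$ let
$\cE_k$ be the sum of $|c_a|^2$ over all packets and all slabs of level $k$. Let
$v_J$ be the function $v_I$ at the top level.

Apply \eqref{2.5} twice, and apply \eqref{3.9} with $D=r_{k+1}$ to each pair of
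distinct children. Summing over the slabs $I$ of level $k+1$ gives
\[
\cE_{k+1}\le\sum_I\|f_I\|_2^2\le\cE_k+Cr_k^{-\eta/2}\#E .
\]
The increments are summable, so every $\cE_k$ obeys the bound in \eqref{4.7}.
This proves \eqref{4.3}, and it shows that $\cE_k\lesssim\alpha^2\#E$.

Let $e_k$ be the sum of the terms of level $k$ that were discarded for violating
\eqref{3.7}. We claim that their coefficients satisfy
\begin{equation}\label{4.8}
r_k^{-\nu/2}\sum|c_a|\lesssim r_k^{-\delta/2}\#E .
\end{equation}
Write $r=r_k$, and consider the three conditions in turn.

The terms with $d_I(E_I,a)>r^\delta$ contribute $O(r^{-N}\#E)$. For $k=0$ this
follows from \eqref{4.5}. For $k\ge1$ choose $K^\delta$ larger than the constant
in Lemma~\ref{inherit}. Then such an $a$, flowed to the base time of a child
$I'$, is at $\rho_{r/K,r}$-distance at least $(r/K)^\delta$ from every packet of
$v_{I'}$. The coefficients of $v_{I'}$ have $\ell^1$ norm $O(r^C\#E_{I'})$, so
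\eqref{2.6} gives the bound.

The other terms with $a\notin\cG$ number $O(r^{\nu-\eta}\#E)$, by \eqref{3.5}.
By the Cauchy--Schwarz inequality they contribute $O(r^{-\eta/2}\alpha\#E)$.
Finally, the terms with $|c_a|>r^{\delta-\nu/2}$ contribute at most
$r^{-\delta}\cE_k\lesssim r^{-\delta}\alpha^2\#E$. As $A$ is large, \eqref{4.8}
follows.

Lemma~\ref{support}(a) now gives
$\|e_k\|_1\lesssim r_k^{-\delta/3}R^\nu\#E$. Summing over $k$ completes the
proof of \eqref{4.4}.

\emph{Adding the blocks.} Let $J=[R,2R)$ and $J'=[R',2R')$ with $R'\le R/4$. Let
$j$ be the highest level of $J$ with $r_j\le(R')^{10}$. Then
\[
v_J=\sum_{I\text{ of level }j}v_I-\sum_{k>j}e_k .
\]
Use Lemma~\ref{far} with $v=v_{J'}$ and $D=2R$. Apply \eqref{3.9} to the first
sum, and \eqref{3.8} and \eqref{4.8} to the second. This gives
\[
|\langle v_{J'},v_J\rangle|\lesssim
\Bigl((R')^{-\eta/2}+(R')^{2\delta}\sum_{k>j}r_k^{-\delta/3}\Bigr)
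\Bigl(\frac R{R'}\Bigr)^\nu\#E_J
\lesssim(R')^{-\delta}\Bigl(\frac R{R'}\Bigr)^\nu\#E_J .
\]
After multiplication by $(RR')^\nu$ these bounds add up to $O(\fm)$. Neighboring
blocks and the last $O(1)$ blocks are handled by the Cauchy--Schwarz and
triangle inequalities. Hence
\[
\Bigl\|\sum_JR^\nu v_J\Bigr\|_2^2\lesssim L^\e\alpha^{2-p_0}\fm .
\]
The set $\bigcup X_J$ has measure $O(L^\e\alpha^{-p_0}\fm)$. Outside it,
$f-\sum R^\nu v_J$ has $L^1$ norm $O(\alpha^{-1}\fm)$. Chebyshev's inequality
gives \eqref{4.2}.
\end{proof}

\section{Summing Over the Frequencies}

We return to $M$ and to the undilated operator $P$. As in \cite{Se} and
\cite{LS}, the frequencies will be combined with the Fefferman--Stein sharp
function. Let $\cA_\ell f(x)$ be the $L^2$ average of $f$ over the ball of
radius $\ell$ about $x$, and put $w_\la(t)=(1+\la|t|)^{\nu(1-2/q)}$.

We first note that for $q_n<q<\infty$ there is a $c_2>0$ such that
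\begin{equation}\label{5.1}
\int_{2^j/\la\le|t|\le T}\|\cA_{2^j/\la}U(t)\beta(P/\la)f\|_q^q\,
w_\la(t)^{-q}\la\,dt\lesssim2^{-c_2j}\|f\|_q^q,\qquad j\ge0 .
\end{equation}
Without the gain this follows from \eqref{1.5}. By interpolation it is enough to
show that, for these $t$,
\[
\|\cA_{2^j/\la}U(t)\beta(P/\la)f\|_\infty
\lesssim2^{-j/4}(\la|t|)^\nu\|f\|_\infty .
\]
To see this, work on $M_\la$ with $r=2^j$ and $R=\la|t|$. Let $v$ be supported
in a ball of radius $r$, with $\|v\|_2=1$. Apply Lemma~\ref{support}(b) with
$\Lambda=r^\e$, using the Cauchy--Schwarz inequality on $X$ and the $L^1$ bound
off $X$. The evolution of $\beta(P)v$ then has $L^1$ norm
$O(r^{1/2+C\e}R^\nu)$. By duality the averages in question are
$O(r^{C\e-\nu}R^\nu\|f\|_\infty)$, as required.

\begin{lmm}\label{sharp}
For finitely many dyadic $\la\ge1$ let $\kappa_\la$ be measures on $[-T,T]$ of
total variation at most one. Put
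$S_\la=\int U(t)\beta(P/\la)\,d\kappa_\la(t)$, and let $S_\la^j$ be the part of
this integral with $|t|\ge2^j/\la$. Then, for $2<q<\infty$,
\[
\Bigl\|\sum_\la S_\la f\Bigr\|_q\lesssim\|f\|_q
+\Bigl(\sum_\la\|S_\la f\|_q^q\Bigr)^{1/q}
+\sum_{j\ge1}\Bigl(\sum_\la\|\cA_{2^j/\la}S_\la^jf\|_q^q\Bigr)^{1/q}.
\]
\end{lmm}

\begin{proof}
The sum has $L^2$ norm $O(\|f\|_2)$. So it suffices to bound its mean
oscillation over a ball $B\ni x$ of dyadic radius $\ell$. Let $\cM$ be the
Hardy--Littlewood maximal operator.

A term with $\la<1/\ell$ has oscillation $O(\la\ell\,\cM S_\la f(x))$. These
terms contribute $O(\sup_\la\cM S_\la f(x))$ in all. For the other terms write
$2\ell=2^j/\la$. The parts with $|t|\ge2\ell$ contribute
$O(\sum_j\sup_\la\cA_{2^j/\la}S_\la^jf(x))$.

The parts with $|t|<2\ell$ add up to a bounded function of $P$. By finite
propagation speed its kernel is $O(\ell\dist^{-n-1})$ at distances exceeding
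$4\ell$. These parts therefore contribute $O((\cM|f|^2(x))^{1/2})$. Replace the
suprema by $\ell^q$ norms and integrate.
\end{proof}

Below we put $f_\la=\tilde\beta(P/\la)f$, where $\tilde\beta=1$ on the support
of $\beta$. Interpolation between $L^2$ and $L^\infty$ gives
$\sum\|f_\la\|_q^q\lesssim\|f\|_q^q$. Finitely many low eigenvalues can be
ignored.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Use Lemma~\ref{sharp} with every $\kappa_\la$ equal to the unit mass at $t$, and
take the $L^q$ norm in $t$. Since $w_\la(t)^q/\la\lesssim\la^{q\sigma(q)}$,
\eqref{1.5} and \eqref{5.1} give
\[
\|U(t)f\|_{L^q([-T,T]\times M)}\lesssim\|f\|_q
+\Bigl(\sum_\la\la^{q\sigma(q)}\|f_\la\|_q^q\Bigr)^{1/q}
\lesssim\|f\|_{W^{\sigma(q),q}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Assume \eqref{1.4}. We prove boundedness on $L^q$, where $q=p'$. Let
$K_\la(\theta)$ be the kernel of $\beta(P/\la)m(P)$, as a function of distance.
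Up to a constant this operator is
$\int_0^\pi K_\la(\theta)A_\theta\sin^{2\nu}\theta\,d\theta$, where $A_\theta$
is the mean over spheres of radius $\theta$. Now $A_{\pi-\theta}$ is $A_\theta$
composed with the antipodal map. So it suffices to bound the sum over $\la$ of
the integrals over $[0,\frac\pi2]$, each composed with $\tilde\beta(P/\la)^2$.

The Mehler--Dirichlet formula says that
\[
A_\theta=c_n(\sin\theta)^{1-2\nu}\int_{-\theta}^\theta
(\cos t-\cos\theta)^{\nu-1}U(t)\,dt .
\]
For $\theta\le\frac\pi2$ the density here is
$\theta^{-1}(1-t^2/\theta^2)_+^{\nu-1}$ times a uniformly smooth function of
$t/\theta$. Its Fourier transform is thus
$\sum_\pm e^{\pm i\theta\tau}b_\pm(\theta\tau)$, where the $b_\pm$ are symbols
of order $-\nu$, uniformly in $\theta$. It follows that our operators have the
form $\int\kappa_\la(t)U(t)\tilde\beta(P/\la)\,dt$, with
\[
|\kappa_\la(t)|\lesssim\int_0^{\pi/2}
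\frac{|K_\la(\theta)|\,\theta^{2\nu}}{(1+\la\theta)^\nu}\,
\frac{\la\,d\theta}{(1+\la\,||t|-\theta|)^N}.
\]
The part with $|t|>2$ has operator norm $O(\la^{-1})$, which is summable. By
Young's inequality and \eqref{1.4},
\[
\la^{-1/q}\|w_\la\kappa_\la\|_{L^p(\R)}
\lesssim\la^{-n/q}\|K_\la\|_{L^p(S^n)}\lesssim1 .
\]
Since $\nu(q-2)>1$, this also gives $\|\kappa_\la\|_1\lesssim1$. Apply
Lemma~\ref{sharp} with the cutoff $\tilde\beta$. H\"older's inequality in $t$,
together with \eqref{1.5} and \eqref{5.1}, bounds its right side by $C\|f\|_q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Up to a bounded factor and a change of $\la$, the Riesz mean is
$(1-P^2/\la^2)_+^\gamma$. Let $\beta$ be a cutoff equal to one near $1$. The
part of the multiplier that is cut off by $1-\beta$ is smooth, and so it is
uniformly bounded on $L^p$. The rest is $\int\kappa(t)U(t)\beta(P/\la)\,dt$,
with $|\kappa(t)|\lesssim\la(1+\la|t|)^{-1-\gamma}$. As $U$ has period $4\pi$
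and $\gamma>0$, we may periodize $\kappa$ and keep the same bound on
$|t|\le2\pi$.

On $M_\la$ the image of $f$ under this operator is the integral in \eqref{4.1},
with $|h(t,y)|\lesssim\langle t\rangle^{-2/p}|f(y)|$. This function has
$L^{p,\infty}$ norm $O(\|f\|_p)$ for the measure $\langle t\rangle\,dt\,dy$. By
real interpolation, \eqref{4.1} holds with $L^{p,\infty}$ on both sides, and the
corollary follows.
\end{proof}

\end{document}
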